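\documentclass[11pt,a4paper]{amsart}
\usepackage[centering,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}\def\F{\mathbb{F}}\def\C{\mathbb{C}}
\def\Oo{\mathcal{O}}\def\KK{\mathcal{K}}\def\QQ{\mathcal{Q}}\def\EE{\mathcal{E}}
\def\CC{\mathcal{C}}\def\TT{\mathcal{T}}\def\LL{\mathcal{L}}
\def\ba{\mathbf{a}}\def\bx{\mathbf{x}}\def\by{\mathbf{y}}\def\be{\mathbf{e}}
\def\bM{\mathbf{M}}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\cond}{cond}\DeclareMathOperator{\disc}{disc}
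\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Cl}{Cl}

\begin{document}
\title{Density one theorems for twists of composite order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $d>1$ be an integer which is not a prime power. It is expected that $100\%$ of the twists of an elliptic curve by Dirichlet characters of order $d$, ordered by conductor, have rank zero. We prove this for $d=6$ and every curve with a rational $3$-isogeny. For arbitrary $d$, and for every abelian variety over $\Q$, we deduce it from a weak bound for torsion in class groups. We also prove two unconditional results in this generality: rank zero holds for $100\%$ of twists ordered by discriminant and, under a mild condition, for a positive proportion of twists ordered by conductor. For elliptic curves with complex multiplication all of these results give non-vanishing of the twisted central $L$-values.
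\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $A/\Q$ be an abelian variety. For a Dirichlet character $\chi$ cutting out the cyclic field $K_\chi$, put
$$\rk(A,\chi):=\dim_\C\,(A(K_\chi)\otimes\C)^\chi .$$
These numbers determine the rank of $A$ over all abelian fields, and the Birch and Swinnerton-Dyer Conjecture identifies them with the orders of vanishing of $L(A,\chi,s)$ at $s=1$. Let $A$ be an elliptic curve and let $\chi$ run over the characters of a fixed order $d$. For $d=2$ the expected behavior is Goldfeld's Conjecture. For $d\geq3$ the conjectures of David--Fearnley--Kisilevsky \cite{DFK} and Mazur--Rubin \cite{MR2} predict that $\rk(A,\chi)=0$ for $100\%$ of $\chi$. From the point of view of descent there are two kinds of orders:
\begin{enumerate}
\item \emph{Prime powers $d=p^m$}: all twists have the same residual representation at $p$.
\item \emph{All other $d$}: at every prime the residual representation varies with the twist.
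\end{enumerate}
The first kind is the setting of Smith's method \cite{Sm1}, \cite{Sm2}. The first non-vanishing results for the second kind are due to Kriz and Nordentoft \cite{KN}, whose horizontal $p$-adic $L$-functions produce $\gg X/(\log X)^{1-\alpha}$ non-vanishing twists of conductor at most $X$. The twists so produced have density zero. In this paper we prove density one and positive density theorems for orders of the second kind.

\subsection{Non-vanishing Results}
From now on $d>1$ is not a prime power. Let $\KK_d(X)$ be the set of primitive Dirichlet characters of order $d$ and conductor at most $X$. Writing $\sigma_0$ for the divisor function, we have \cite[\S5.2]{KN}
\begin{equation}\label{eq:count}\#\KK_d(X)\asymp X(\log X)^{\sigma_0(d)-2}.\end{equation}
For a prime $p\mid d$ let $d'$ be the prime-to-$p$ part of $d$, let $\psi$ be the prime-to-$p$ part of $\chi$, and let $r_p(\chi)$ be the $p$-rank of the class group of $\Q(A[p])K_\psi$. We call $p$ \emph{$(A,d)$-regular} if $A[p]$ is absolutely irreducible, or if $-1$ is not a power of $p$ modulo $d'$. By the \emph{$p$-torsion conjecture} we mean the bound $\#\Cl_F[p]\ll_{\varepsilon}|\disc F|^\varepsilon$ for number fields $F$ of any fixed degree (see \cite{PTW}).

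\begin{theorem}\label{thm:main}
Let $A/\Q$ be an abelian variety, and suppose that one of the following holds:
\begin{enumerate}
\item $d=6$ and all composition factors of $A[3]$ have order $3$. For example, $A$ is an elliptic curve with a rational $3$-isogeny.
\item For some $p\mid d$ we have $r_p(\chi)\leq(\log X)^{1/6}$ for $100\%$ of $\chi\in\KK_d(X)$.
\item Some $p\mid d$ is $(A,d)$-regular, and the $p$-torsion conjecture holds.
\end{enumerate}
Then
$$\#\{\chi\in\KK_d(X):\rk(A,\chi)=0\}\sim\#\KK_d(X),\quad\text{as }X\to\infty.$$
\end{theorem}
Case (1) is unconditional. To our knowledge it is the first instance of the density one prediction for an order which is not a prime power. The hypothesis in (2) is far weaker than what heuristics of Cohen--Lenstra type suggest: it holds as soon as the mean of $p^{r_p(\chi)}$ is at most a power of $\log X$. By (1) and (3), the $3$-torsion conjecture implies the prediction for the sextic twists of \emph{every} elliptic curve over $\Q$.

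Without any assumption on class groups we obtain the following.

\begin{theorem}\label{thm:uncond}
Let $A/\Q$ be an abelian variety of conductor $N$.
\begin{enumerate}
\item Order the characters of order $d$ and conductor prime to $dN$ by $|\disc K_\chi|$. Then $100\%$ of them satisfy $\rk(A,\chi)=0$.
\item If some $p\mid d$ is $(A,d)$-regular, then
$$\#\{\chi\in\KK_d(X):\rk(A,\chi)=0\}\gg_{A,d}\#\KK_d(X),\quad\text{as }X\to\infty.$$
\end{enumerate}
\end{theorem}

In each case we prove that the Bloch--Kato Selmer group of $V_pA\otimes\chi$ vanishes for a prime $p\mid d$. Together with the converse theorem of Burungale--Tian \cite{BT1} this gives:

\begin{corollary}\label{cor:CM}
Let $A=E$ be an elliptic curve with complex multiplication. Then Theorems \ref{thm:main} and \ref{thm:uncond} hold with $L(E,\chi,1)\neq0$ in place of $\rk(E,\chi)=0$. In particular, for every curve $E:y^2=x^3+k$ we have $L(E,\chi,1)\neq0$ for $100\%$ of sextic characters ordered by conductor.
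\end{corollary}

\begin{remark}
These results fall short of the full prediction in two ways. For the conductor ordering, density one is conditional outside case (1) of Theorem \ref{thm:main}. For curves without complex multiplication we control Selmer groups and ranks; the passage to $L$-values requires the rank zero case of the Bloch--Kato conjecture for the twists, which we do not prove.
\end{remark}

\subsection{Method of Proof}
Fix $p\mid d$. Following \cite{KN}, we modify $\chi$ by characters of order $p$ ramified at \emph{orderly primes}, where the local cohomology vanishes. As observed there, a non-trivial $\psi$ guarantees that such primes have positive density. We cover almost all characters by grids in which $J$ large orderly primes vary. The obstruction to lifting a Selmer class from level $k$ to level $k+1$ is a Cassels--Tate pairing. We show that its $k$-fold difference on a grid is given by a Frobenius element in a Heisenberg extension (Proposition \ref{prop:recip}), and deduce that the pairing is equidistributed (Proposition \ref{prop:key}).

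Two difficulties arise because $\psi$ varies. First, the Heisenberg extensions depend on $\chi$, and their discriminants are much larger than the primes which we vary. We therefore prove a Chebotarev theorem with a power saving outside a sparse set of ramification loci. Second, the residual Selmer group may be very large and its distribution is unknown, so there is no base layer from which to start. Instead we bound the mean size of the level $j$ Selmer group on each piece of a grid by a multiple of the \emph{minimal} size there of a Selmer group of fixed level (Proposition \ref{prop:moment}). The residual Selmer rank then enters only through the error term, and this is the only place where class groups are needed.

\subsection{Previous Results}
For prime order, non-vanishing twists were constructed by Fearnley--Kisilevsky--Kuwata \cite{FKK}, and cyclic extensions without new points by Mazur--Rubin \cite{MR1}. Residual Selmer groups in these families are studied in \cite{KMR} and \cite{KP}. The method of \cite{KN} is developed further by Fischer--Nordentoft \cite{FN}. For quadratic twists of elliptic curves, Smith \cite{Sm3} determined the distribution of $2^\infty$-Selmer coranks, and a proof of Goldfeld's Conjecture based on this has been announced in \cite{OA1}.

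Our argument uses several ideas from the literature. Grids, differences of Cassels--Tate pairings, and the comparison of Selmer moments with Tamagawa ratios are due to Smith \cite{Sm1}, \cite{Sm2}. First-order versions of Proposition \ref{prop:recip} occur in work of Morgan \cite{Mo} and in the tame deformations of \cite{OA2}, \cite{BT2}. Chebotarev theorems for almost all fields were developed in \cite{PTW} and \cite{LS}.

\subsubsection{Notation}
We identify Dirichlet characters with characters of $G_\Q$, and write $\chi=\prod_\ell\chi_\ell$ for the decomposition into \emph{components} of prime power conductor. We fix a decomposition group $G_v$ at each place $v$. We put $e(t)=e^{2\pi it}$ and $[g,h]=ghg^{-1}h^{-1}$. For a finite $p$-primary Galois module $M$ we put $M^\vee=\Hom(M,\mu_{p^\infty})$.

\section{Selmer Groups of Twists}\label{sec:selmer}
In this section we set up the Selmer groups of finite level and the pairing which controls how their classes lift.

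Fix $p\mid d$, so that $d'>1$. Put $L=\Q_p(\mu_d)$ and $\Oo=\Z_p[\mu_d]$, and regard characters as $\Oo^\times$-valued. Fix $\zeta,s\in\mu_d$ of orders $p$ and $d'$, and put $\varpi=\zeta-1$. Let $\Sigma$ be a finite set of places containing $\infty$ and the divisors of $d$. Let $V$ be an irreducible representation of $G_\Q$ over $L$ which is unramified outside $\Sigma$, de Rham at $p$, and \emph{balanced}:
$$\dim_L D_{\mathrm{dR}}(V)/\mathrm{Fil}^0=\dim_LV^+=\dim_LV^-,$$
where $V^\pm$ are the eigenspaces of complex conjugation. All implied constants may depend on $V$, $d$ and $\Sigma$.

\subsection{Lattices and Separated Characters}
By a \emph{lattice} we mean a Galois stable $\Oo$-lattice in $V$. If $T$ is a lattice, then each element of the compact set $T\setminus\varpi T$ generates a lattice, which depends on the element in a locally constant way by Nakayama's lemma. Hence there is a finite set $\mathfrak L$ of representatives for the lattices modulo $\varpi^\Z$, and there is an integer $m_0\geq1$ such that for all lattices $T,T'$,
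\begin{equation}\label{eq:lattice}
T'\subset T,\quad T'\not\subset\varpi T\quad\Longrightarrow\quad\varpi^{m_0}T\subset\varpi T'.
\end{equation}

A character $\chi$ of order $d$ is \emph{separated} if the orders of its components outside $\Sigma$ have least common multiple $d$. We only consider separated characters until Section \ref{sec:appl}. Let $G^\circ$ be the subgroup of $\ker\chi$ acting trivially on $V$ and on $\mu_{p^\infty}$. The inertia groups outside $\Sigma$ generate a central subgroup of $G_\Q/G^\circ$, which $\chi$ identifies with $\mu_d$. Let $M$ be a finite subquotient of $V(\chi)$, or the dual of one. Then every Galois stable subgroup of $M$ is an $\Oo$-module. Since $s-1$ is a unit, all cohomology groups of $G_\Q/G^\circ$ with values in $M$ vanish, so
\begin{equation}\label{eq:sah}
H^0(\Q,M)=0,\qquad H^1(\Q,M)\hookrightarrow\Hom(G^\circ,M).
\end{equation}
We call a class in $H^1(\Q,M)$ \emph{generating} if its image in every simple quotient of $M$ is non-zero. By \eqref{eq:sah}, a generating class maps $G^\circ$ onto $M$.

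\subsection{The Cassels--Tate Pairing}
Let $M=T/T'$ for lattices $T'\subset T$. Let $H^1_f(G_v,T(\chi))$ be the preimage of the Bloch--Kato subspace $H^1_f(G_v,V(\chi))$, and let $\LL_v(M)$ be its image in $H^1(G_v,M(\chi))$. Write $\Sel(M,\chi)$ for the Selmer group with these local conditions, and $\Sel^\vee(M,\chi)\subset H^1(\Q,M(\chi)^\vee)$ for the one with the orthogonal conditions. By \eqref{eq:sah} and the Greenberg--Wiles formula \cite[Theorem 8.7.9]{NSW},
$$\TT(M,\chi):=\frac{\#\Sel(M,\chi)}{\#\Sel^\vee(M,\chi)}=\prod_v\frac{\#\LL_v(M)}{\#H^0(G_v,M(\chi))}.$$
We omit $\chi$ when it is understood.

Three nested lattices give an exact sequence $0\to M_1\to M_2\to M_3\to0$. From the definition, $\LL_v(M_3)$ is the image of $\LL_v(M_2)$ and $\LL_v(M_1)$ is its preimage. Hence $\TT(M_2)=\TT(M_1)\TT(M_3)$, and $\Sel(M_1)$ is the kernel of $\Sel(M_2)\to\Sel(M_3)$, and likewise for the duals. For $M=T/\varpi T$, the factor of $\TT(M)$ at $v$ is $\#(\Oo/\varpi)$ raised to the power $\dim H^1_f(G_v,V(\chi))-\dim H^0(G_v,V(\chi))$. These exponents sum to zero because $V$ is balanced \cite[\S3]{BK}. Thus
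\begin{equation}\label{eq:tam}\TT(T/\varpi^jT)=1\quad\text{for all }j\geq0.\end{equation}

By Morgan--Smith \cite[Theorem 1.3]{MS}, extending Flach \cite{Fl}, there is a bilinear pairing
$$\langle\ ,\ \rangle:\Sel(M_3)\times\Sel^\vee(M_1)\to\Q/\Z$$
whose kernels are the images of $\Sel(M_2)$ and of $\Sel^\vee(M_2)$. It is computed on cocycles $x,y$ as follows. Lift $x$ to a cochain $\tilde x$ with values in $M_2$. Choose a global $2$-cochain $\varrho$, with values in $\overline\Q^\times$, such that $d\varrho=d\tilde x\cup y$. For each $v$ lift $x|_{G_v}$ to a cocycle $x_v$ with class in $\LL_v(M_2)$. Then
\begin{equation}\label{eq:CT}
\langle x,y\rangle=\sum_v\inv_v\big((\tilde x-x_v)\cup y-\varrho\big).
\end{equation}
The description of the left kernel shows that $x\in\Sel(M_3)$ has exactly
\begin{equation}\label{eq:lifts}
\TT(M_1)\sum_{y\in\Sel^\vee(M_1)}e(\langle x,y\rangle)
\end{equation}
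lifts to $\Sel(M_2)$, and that
\begin{equation}\label{eq:lower}
\#\Sel(M_2)\geq\TT(M_1)\,\#\Sel(M_3).
\end{equation}

\subsection{Degenerate Pairs}
Let $Q$ be a quotient of $(T/\varpi T)(\chi)$, and write $(\ ,\ )$ for the pairing $Q\times Q^\vee\to\mu_p$. We write $\mu_p$ additively.

\begin{definition}
Let $\bar x\in H^1(\Q,Q)$ be generating and let $y\in H^1(\Q,Q^\vee)$. The pair $(\bar x,y)$ is \emph{$k$-degenerate} if
$$(\bar x(u),y(w))=(-1)^{k-1}(\bar x(w),y(u))\quad\text{for all }u,w\in G^\circ.$$
\end{definition}

Let $h$ be the maximum over $T\in\mathfrak L$ of the number of Galois equivariant bi-additive pairings of $(T/\varpi T)(\chi)$ with itself into $\mu_p$. Let $h_k(T)$ be the number of such pairings which are $(-1)^{k-1}$-symmetric. These numbers do not depend on the separated character $\chi$.

\begin{lemma}\label{lem:deg}
Let $\bar x$ be generating.
\begin{enumerate}
\item At most $h_k(T)$ classes $y$ make $(\bar x,y)$ $k$-degenerate, and $h_k(T)h_{k+1}(T)\leq h$.
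\item If $y\neq0$, then one of $(\bar x,y)$ and $(\bar x,sy)$ is not $k'$-degenerate for some $k'\in\{k,k+1\}$.
\item If $-1$ is not a power of $p$ modulo $d'$, or if $V$ is residually absolutely irreducible, then $h\leq\#(\Oo/\varpi)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $(\bar x,y)$ is $k$-degenerate. As $\bar x(G^\circ)=Q$, we have $y(w)=0$ whenever $\bar x(w)=0$. Hence $b(\bar x(u),\bar x(w)):=(\bar x(u),y(w))$ defines an equivariant $(-1)^{k-1}$-symmetric pairing on $Q$. It determines $y$ by \eqref{eq:sah}. This gives the first claim.

If $p$ is odd, no non-zero pairing is both symmetric and antisymmetric. If $p=2$, then $d'\geq3$, so $s-s^{-1}$ is a unit. Suppose in this case that $b$ and $b(s\,\cdot,\cdot)$ are both symmetric. Equivariance gives $b(st,st')=b(t,t')$, so
$$b(st,t')=b(st',t)=b(t,st')=b(s^{-1}t,t'),$$
and $b=0$. These two facts give the rest of (1), and (2).

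For (3), the eigenvalues of $s$ on $Q\otimes_{\F_p}\overline\F_p$ are the $p$-power powers of one primitive $d'$th root of unity. In the first case no two of them have product $1$, so $h=1$. In the second case let $Q=(T/\varpi T)(\chi)$ and $n=\dim V$. By Burnside's theorem and Nakayama's lemma, $\Z_p[G_\Q]$ acts on $Q$ through the full ring $M_n(\Oo/\varpi)$. The sum $W$ of the images of all equivariant maps $Q\to Q^\vee$ is a module over this ring. Hence the number of such maps is $(\#W)^{1/n}\leq\#(\Oo/\varpi)$.
\end{proof}

\section{Orderly Primes}\label{sec:orderly}
In this section we vary a character at orderly primes and compute the effect on the Cassels--Tate pairing.

\subsection{Grids}
Let $F_0$ be the field cut out by $\mu_p$ and the simple subquotients of a lattice. We call $\ell\notin\Sigma$ \emph{orderly} for $\chi$ if $\ell$ splits completely in $F_0$, $\psi$ is unramified at $\ell$, and $\psi(\ell)\neq1$. This is a special case of the notion in \cite{KN}. At such a prime, Frobenius acts on each simple subquotient of $T(\chi)$, and on its dual, by a scalar different from $1$. By local duality, the Euler characteristic formula and d\'evissage,
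\begin{equation}\label{eq:acyclic}H^i(G_\ell,W)=0\quad\text{for all }i\end{equation}
whenever $W$ is a finite module built from these simple modules. We call such modules $W$ \emph{admissible}.

\begin{definition}\label{def:grid}
Let $J\geq1$, $0<\eta<1$, and let $X$ be large. Let $\chi_0$ be separated of conductor at most $X$, and let $S$ consist of $\Sigma$ and the primes dividing $\cond\chi_0$. Let $I_1,\dots,I_J\subset[X^\eta,X]$ be disjoint intervals of the form $(P,(1+1/J)P]$ containing no prime of $S$. Let $\Xi_i$ be the set of characters of order $p$ whose conductor is a prime in $I_i$ which is orderly for $\chi_0$. The set $\Gamma=\chi_0\Xi_1\cdots\Xi_J$ is a \emph{grid}. A \emph{cell} of $\Gamma$ is a subset obtained by prescribing the restrictions of each $\xi_i\in\Xi_i$ to all $G_v$, $v\in S$.
\end{definition}

Let $\QQ$ be the set of conductors occurring in the $\Xi_i$, and let $G=G_{S\cup\QQ}$ be the Galois group of the maximal extension unramified outside $S\cup\QQ$. Put
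$$R=R(\chi_0):=\#S+\dim_{\F_p}\Cl_{F_0K_\psi}[p].$$
In this section and the next, the constants in $e^{O(R)}$ and $e^{O(R^2)}$ may also depend on $J$. There are $e^{O(R)}$ cells. By \eqref{eq:acyclic}, $\TT(M,\chi)$ is constant on each cell. If $\varpi M=0$, then so are the module $M(\chi)$ and the groups $\Sel(M,\chi)$ and $\Sel^\vee(M,\chi)$.

Let $W$ be a simple admissible module. By \eqref{eq:acyclic}, every cocycle $G\to W$ factors through $G_S$. Kummer theory over $F_0K_\psi$ therefore gives $\#Z^1(G,W)=e^{O(R)}$. By d\'evissage and the global Euler characteristic formula, $H^1(G,\cdot)$ and $H^2(G,\cdot)$ have size $e^{O(R)}$ for all admissible modules of bounded length. We may also fix a set $B\subset G$ of size $O(R)$ such that
\begin{itemize}
\item no non-zero cocycle with values in a simple admissible module vanishes on $B$;
\item $B$ contains topological generators of the image of $G_v$ for each $v\in S$.
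\end{itemize}

\begin{lemma}\label{lem:B}
Let $W'\subset W$ be admissible $G$-modules. If a cocycle $x:G\to W$ maps $B$ into $W'$, then it maps $G$ into $W'$. In particular, $x$ is determined by $x|_B$.
\end{lemma}
\begin{proof}
We may assume that $W$ is generated by $W'$ and $x(G)$. If $W\neq W'$, the image of $x$ in a simple quotient of $W/W'$ is a non-zero cocycle vanishing on $B$.
\end{proof}

\subsection{Cubes}
Fix a cell $\CC$ and $1\leq k\leq J$. For $\xi$ of order $p$ write $\xi=\zeta^{\alpha_\xi}$ with $\alpha_\xi:G\to\F_p$. A \emph{$k$-cube} is a family
$$\chi^\omega=\chi_0\,\xi_1^{(\omega_1)}\cdots\xi_k^{(\omega_k)}\,\xi_{k+1}\cdots\xi_J\in\CC,\qquad\omega\in\{0,1\}^k.$$
Its \emph{edges} are the homomorphisms $a_i=\alpha_{\xi_i^{(1)}}-\alpha_{\xi_i^{(0)}}$. They vanish on $G_v$ for $v\in S$. A subset of $\CC$ is \emph{$k$-closed} if it contains a $k$-cube whenever it contains the vertices indexed by all but one of the $\omega$.

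We write elements of $\prod_\omega M(\chi^\omega)$ as polynomials $\sum_{I\subset\{1,\dots,k\}}m_I\omega^I$, where $\omega^I=\prod_{i\in I}\omega_i$ and $\omega_i^2=\omega_i$. An element $g$ acts through its action on $M(\chi^{0})$, followed by multiplication by $\prod_i(1+(\zeta^{a_i(g)}-1)\omega_i)$. Hence
\begin{equation}\label{eq:bM}
\bM:=\Big\{\sum_Im_I\omega^I:\ m_I\in\varpi^{|I|}M\Big\}
\end{equation}
is a $G$-submodule containing the constants. The coefficient of $\omega_1\cdots\omega_k$ in a polynomial $m(\omega)$ is $\sum_\omega(-1)^{k-|\omega|}m(\omega)$.

For $z\in M^B$ let $\Omega(z)$ be the set of $\chi\in\CC$ for which there is a cocycle $x_\chi:G\to M(\chi)$ with $x_\chi|_B=z$ and class in $\Sel(M,\chi)$. This cocycle is unique. For $z\in(M^\vee)^B$ define $\Omega(z)$ in the same way using $\Sel^\vee$.

\begin{lemma}\label{lem:closed}
If $\varpi^kM=0$, then $\Omega(z)$ is $k$-closed.
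\end{lemma}
\begin{proof}
The top coefficient vanishes on $\bM$, so $\bM$ injects into the product over all vertices but one. Suppose that these vertices lie in $\Omega(z)$. The corresponding family of cocycles takes constant values on $B$, so by Lemma \ref{lem:B} it comes from a cocycle with values in $\bM$. Evaluating at the remaining vertex gives a cocycle which equals $z$ on $B$. On $G_v$, $v\in S$, it agrees with the others, and at $\QQ$ there is no local condition. So its class lies in the Selmer group. The dual case is identical.
\end{proof}

\subsection{A Reciprocity Law}\label{sec:recip}
Let $\widetilde M$ be a quotient of two lattices with $\varpi^{k+1}\widetilde M=0$, and put
$$Q=\varpi^k\widetilde M,\qquad M=\widetilde M/Q.$$
From now on $Q$ carries the action twisted by $\chi_0$, which is also the action twisted by any $\chi\in\Gamma$. Multiplication by $\varpi^k$ gives a surjection $M\to Q$. Fix $z\in M^B$ with $\Omega(z)\neq\emptyset$ and a cocycle $y$ with class in $\Sel^\vee(Q)$. By Lemma \ref{lem:B}, the cocycle $\bar x:=\varpi^kx_\chi$ is independent of $\chi\in\Omega(z)$. Its class lies in $\Sel(Q)$.

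Let $\ba=(a_1,\dots,a_{k-1})$ be homomorphisms $G\to\F_p$ vanishing on $G_v$ for $v\in S$. Put
$$\mathcal D=\F_p[\epsilon_1,\dots,\epsilon_{k-1}]/(\epsilon_1^2,\dots,\epsilon_{k-1}^2),\qquad\epsilon=\epsilon_1\cdots\epsilon_{k-1}.$$
Let $Q_\ba=Q\otimes\mathcal D$ and $Q_\ba^\vee=Q^\vee\otimes\mathcal D$, with the actions twisted by $\prod(1+a_i\epsilon_i)$ and $\prod(1-a_i\epsilon_i)$ respectively. We pair them into $\mu_p$ by extending $(\ ,\ )$ $\mathcal D$-bilinearly and taking the coefficient of $\epsilon$. Call $\ba$ \emph{liftable} if there are cocycles
$$\bx:G\to Q_\ba,\qquad\by:G\to Q_\ba^\vee,\qquad\bx|_B=\bar x|_B,\quad\by|_B=y|_B.$$
These are unique and have constant terms $\bar x$ and $y$. They agree with $\bar x$ and $y$ on $G_v$ for $v\in S$. By \eqref{eq:acyclic} they factor through $G_{S\cup\QQ_\ba}$, where $\QQ_\ba\subset\QQ$ is the set of primes at which $\ba$ ramifies. Also by \eqref{eq:acyclic}, for $\ell\in\QQ$ we have $\bx|_{G_\ell}=db_\ell$ for a unique $b_\ell\in Q_\ba$.

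The class of $\bx\cup\by$ in $H^2(G_{S\cup\QQ_\ba},\mu_p)$ is locally trivial at $\QQ_\ba$. At $v\in S$ this cocycle vanishes if $k\geq2$, and if $k=1$ its class vanishes by orthogonality of the local conditions. Since $\Q$ has class number one, the Hasse principle for the Brauer group gives a cochain $\gamma$ on $G_{S\cup\QQ_\ba}$ with $d\gamma=\bx\cup\by$. Then
$$\kappa_\ell:=\gamma-b_\ell\cup\by\in Z^1(G_\ell,\mu_p),\qquad\ell\in\QQ.$$
After adding to $\gamma$ Kummer cocycles of primes in $\QQ_\ba$, all $\kappa_\ell$ are unramified. We fix such a $\gamma$ for each liftable $\ba$. For $\xi$ of order $p$ and conductor $\ell\in\QQ$ we put
$$\Phi_\ba(\xi):=\inv_\ell(\alpha_\xi\cup\kappa_\ell).$$

\begin{proposition}[Reciprocity law]\label{prop:recip}
Let $(\chi^\omega)$ be a $k$-cube in $\Omega(z)$ with edges $a_1,\dots,a_k$. Suppose that $\by$ exists for $\ba=(a_1,\dots,a_{k-1})$. Then $\ba$ is liftable and
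$$\sum_\omega(-1)^{k-|\omega|}\langle x_{\chi^\omega},y\rangle=\Phi_\ba(\xi_k^{(1)})-\Phi_\ba(\xi_k^{(0)}).$$
\end{proposition}
\begin{proof}
Define $\bM$ and $\widetilde\bM$ by \eqref{eq:bM}. By Lemma \ref{lem:B} the family $(x_{\chi^\omega})$ takes values in $\bM$. Compose it with a set-theoretic section $\bM\to\widetilde\bM$ which sends constants to constants. This gives lifts $\tilde x_\omega$, which we use in \eqref{eq:CT}. Put $u=\sum(-1)^{k-|\omega|}d\tilde x_\omega$, a $2$-cocycle with values in $Q$.

Adjoin a variable $\epsilon_k$ with $\epsilon_k^2=0$, and twist the action by $1+a_k\epsilon_k$. The map
$$\widetilde\bM\to Q_\ba\oplus\epsilon_kQ_\ba,\qquad\sum_Im_I\omega^I\mapsto\sum_I\varpi^{k-|I|}m_I\prod_{i\in I}\epsilon_i$$
is equivariant, because $(\zeta^a-1)/\varpi\equiv a\bmod\varpi$ and $\varpi Q=0$. Write $\bx+\epsilon_k\be$ for the image of $(\tilde x_\omega)$. The coboundary $(d\tilde x_\omega)$ has all its coefficients in $Q$, so its image is $\epsilon\epsilon_ku$. Therefore
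\begin{equation}\label{eq:de}d\bx=0,\qquad d\be+a_k\cup\bx=\epsilon u.\end{equation}
On $B$ the family $(\tilde x_\omega)$ is constant, so $\bx|_B=\bar x|_B$ and $\ba$ is liftable.

By \eqref{eq:de}, the cochain $\varrho:=\be\cup\by-a_k\cup\gamma$ satisfies $d\varrho=u\cup y$. It differs from the alternating sum of the cochains $\varrho_\omega$ in \eqref{eq:CT} by a global cocycle, whose invariants sum to zero. So the sum to be computed equals
$$\sum_v\inv_v(t_v\cup y-\varrho),\qquad t_v:=\sum_\omega(-1)^{k-|\omega|}(\tilde x_\omega-x_{\omega,v}),\qquad dt_v=u|_{G_v}.$$
Outside $S\cup\QQ$ everything is unramified and the terms vanish. For $v\in S$, the restrictions of $x_{\chi^\omega}$ and $\tilde x_\omega$ to $G_v$ do not depend on $\omega$, and we may choose $x_{\omega,v}$ independent of $\omega$. Then $t_v$, $\be$ and $a_k$ vanish on $G_v$, and so does the term at $v$.

Let $\ell\in\QQ$. By \eqref{eq:de} the cochain $\epsilon t_\ell-\be+a_k\cup b_\ell$ is a cocycle on $G_\ell$, hence a coboundary by \eqref{eq:acyclic}. Thus
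$$t_\ell\cup y-\varrho=(\epsilon t_\ell-\be)\cup\by+a_k\cup\gamma$$
is cohomologous to $a_k\cup\kappa_\ell$. Since $\kappa_\ell$ is unramified, $\inv_\ell(\alpha_\xi\cup\kappa_\ell)=0$ unless $\xi$ has conductor $\ell$. Summing over $\ell$ gives the formula.
\end{proof}

The cocycle $\by$ can be supplied by a coloring argument.

\begin{lemma}\label{lem:color}
There is a coloring of $\Xi_1\times\dots\times\Xi_{k-1}$ by $e^{O(R)}$ colors such that $\by$ exists for every $k$-cube in $\CC$ whose vertices all have the same color.
\end{lemma}
\begin{proof}
Choose an $\F_p$-linear map $\mathrm{cl}:C^2(G,Q^\vee)\to H^2(G,Q^\vee)$ extending the class map on cocycles. Choose also an $\F_p$-linear map $\iota:C^2(G,Q^\vee)\to C^1(G,Q^\vee)$ with $d\iota(u)=u$ for every coboundary $u$. For arbitrary homomorphisms $a_1,\dots,a_{k-1}$ set $y_\emptyset=y$, and for non-empty $I\subset\{1,\dots,k-1\}$ define recursively
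$$u_I=-\sum_{\emptyset\neq I'\subset I}(-1)^{|I'|}\Big(\prod_{i\in I'}a_i\Big)\cup y_{I\setminus I'},\qquad y_I=\iota(u_I),\qquad\Psi_I=(\mathrm{cl}(u_I),\,y_I|_B).$$
Here the product of the $a_i$ is pointwise. Each $\Psi_I$ is multilinear in $(a_i)_{i\in I}$ and takes $e^{O(R)}$ values.

The cochain $\sum_Iy_I\prod_{i\in I}\epsilon_i$ is a cocycle with values in $Q_\ba^\vee$ exactly when $dy_I=u_I$ for all non-empty $I$. If these equations hold for the proper subsets of $I$, then $u_I$ is a cocycle. By induction, $\by$ exists if all $\Psi_I$ vanish. Now color $(\xi_1,\dots,\xi_{k-1})$ by the values $\Psi_I((\alpha_{\xi_i})_{i\in I})$. By multilinearity, the value of $\Psi_I$ on the edges of a cube is an alternating sum of its values at vertices. It therefore vanishes for a monochromatic cube.
\end{proof}

\section{Equidistribution on Grids}\label{sec:equi}
In this section we show that the pairings of non-degenerate pairs are equidistributed, and deduce that few characters in a grid have a non-zero Bloch--Kato Selmer group.

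\subsection{A Chebotarev Theorem for Almost All Ramification Loci}
For an Artin character $\pi$ of $G_\Q$, let $q(\pi)$ be the product of its ramified primes.

\begin{lemma}\label{lem:cheb}
Let $n_0,D\geq1$ and $\vartheta>0$. There are $\nu,c>0$ and a set $\EE$ of squarefree integers with $\#(\EE\cap[1,Z])\ll Z^\vartheta$ which have the following property. Let $\pi\neq1$ be an irreducible character of a Galois extension of $\Q$ of degree at most $n_0$. Put $q=q(\pi)$ and $\Theta(P)=\sum_{\ell\leq P,\,\ell\nmid q}\pi(\Frob_\ell)$.
\begin{enumerate}
\item If $q\notin\EE$, then $\Theta(P)\ll P(P^{-\nu}+q^{-D})\log^2(qP)$.
\item If $q\leq P^{n_0}$, and either $q\notin\EE$ or $q\leq(\log P)^2$, then $\Theta(P)\ll P\exp(-c\sqrt{\log P})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $F\neq\Q$ be Galois of degree at most $n_0$, and let $q(F)$ be the product of its ramified primes. Then $|\disc F|\ll q(F)^{O(1)}$. Call a character $\phi$ of $\Gal(F/\Q)$ \emph{new} if it is induced from a linear character of a subgroup and all its irreducible constituents are faithful. Then $L(t,\phi)$ is an entire Hecke $L$-function. By the induction theorem of Lemke Oliver--Smith \cite{LS}, every faithful irreducible character of a finite group is a linear combination of new characters.

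Call $F$ \emph{bad} if the $L$-function of some new character has a zero $\rho$ with $\operatorname{Re}\rho\geq1-\nu$ and $|\operatorname{Im}\rho|\leq q(F)^D$. Let $\EE$ be the set of $q(F)$ with $F$ bad. Then (1) follows from the truncated explicit formula \cite[Chapter 5]{IK}, applied to the new characters of the field cut out by $\pi$. For $q\geq\exp(\sqrt{\log P})$, (2) follows from (1). For smaller $q$ it follows from the classical zero-free region. Indeed, a possible exceptional zero is at most $1-\nu$ if $q\notin\EE$, and it is controlled by the theorems of Stark \cite{St} and Siegel if $q\leq(\log P)^2$.

It remains to bound the number $n_1$ of bad fields with $q(F)\leq Z$, for which we use the Hal\'asz--Montgomery method. For each such field choose a new character $\phi_j$ and a zero $\rho_j$ as above. Let $f_j$ be the completely multiplicative function with $f_j(\ell)=\phi_j(\Frob_\ell)$ at unramified $\ell>\ell_0$, and $f_j(\ell)=0$ at other primes. Take $\ell_0$ large enough that $|f_j(n)|\leq n^\nu$, and assume $\nu<1/24$.

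On $\operatorname{Re}t\geq3/4$ the series $\sum f_j(n)n^{-t}$ and $\sum f_i(n)\overline{f_j(n)}n^{-t}$ are the products of $L(t,\phi_j)$ and $L(t,\phi_i\overline{\phi_j})$ with holomorphic functions of size $Z^{O(1)}$. For $i\neq j$ the characters $\phi_i$ and $\phi_j$ have no common constituent. By Mackey's formula $L(t,\phi_i\overline{\phi_j})$ is then a product of entire Hecke $L$-functions. By convexity, all these series, apart from those with $i=j$, are $\ll(Z(1+|t|))^{O(1)}$ on this half-plane.

Let $U=Z^C$ with $C$ large in terms of $n_0$ and $D$, and put $b(n)=\sum_{m\mid n,\,m\leq U}\mu(m)$. Apply Mellin inversion and move the contour to the line on which the Dirichlet series has argument of real part $3/4$. The zero $\rho_j$ cancels the pole of the gamma function, and we get
$$\sum_nb(n)f_j(n)n^{-\rho_j}e^{-n/U^2}\ll Z^{O(1)}U^{-1/4+3\nu}=o(1).$$
Since $b(1)=1$ and $b(n)=0$ for $1<n\leq U$, the terms with $n>U$ have a sum of modulus at least $1/2$. Add these sums over $j$ with suitable unimodular coefficients, and apply Cauchy--Schwarz in $n$. Using $e^{-n/U^2}\leq2(e^{-n/U^2}-e^{-n/U})$ for $n>U$, we obtain
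$$n_1^2\ll(\log Z)^4\sum_{i,j}\Big|\sum_nf_i(n)\overline{f_j(n)}\,n^{1-\rho_i-\overline{\rho_j}}\big(e^{-n/U^2}-e^{-n/U}\big)\Big|.$$
A diagonal term is $\ll U^{8\nu}$. The Mellin transform of the weight is holomorphic at $0$, so the same shift of contour bounds an off-diagonal term by $Z^{O(1)}U^{-1/4+2\nu}\ll Z^{-1}$. Hence $n_1\ll U^{8\nu}(\log Z)^4$, which is $\ll Z^\vartheta$ for small $\nu$.
\end{proof}

\subsection{Equidistribution of the Pairing}
We say that a character \emph{avoids} $\EE$ if no $q\in\EE$ with $q>\log X$ is a product of primes lying in $\Sigma$ or dividing its conductor. For $m\mid d$, $m>1$, let $n_m(\chi)$ be the product of the primes $\ell\notin\Sigma$ at which $\chi_\ell$ has order exactly $m$.

Suppose that $\chi_0$ is separated, has conductor at most $X$, and avoids a set $\EE$ from Lemma \ref{lem:cheb}, with $n_0$ large in terms of $\eta$. Apply part (2) of that lemma to the characters of $\Gal(F_0K_\psi/\Q)=\Gal(F_0/\Q)\times\Gal(K_\psi/\Q)$. For $X^\eta\leq P\leq X$ this gives
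\begin{equation}\label{eq:orderly}
\#\{\ell\in(P,(1+1/J)P]:\ell\text{ orderly}\}\sim\frac{1-1/d'}{[F_0:\Q]}\cdot\frac{P}{J\log P}.
\end{equation}

\begin{proposition}[Equidistribution]\label{prop:key}
Given $J,\eta,D$, there are $c,\beta_0>0$ and a set $\EE$ with $\#(\EE\cap[1,Z])\ll Z^{1/4}$ such that the following holds for large $X$. Let $\Gamma$ be a grid such that $\chi_0$ avoids $\EE$. Put $\Delta=\exp(-c\sqrt{\log X})$. If $n_d(\chi_0)\geq X^\beta$ for a fixed $0<\beta\leq\beta_0$, we may instead put $\Delta=X^{-D\beta}$.

In the setting of Section \ref{sec:recip}, suppose that $\bar x$ is generating and that $(\bar x,y)$ is not $k$-degenerate. Then for every $k$-closed set $\Omega\subset\Omega(z)$,
$$\Big|\sum_{\chi\in\Omega}e(\langle x_\chi,y\rangle)\Big|\leq\Delta\,e^{O(R)}\,\#\Gamma.$$
\end{proposition}
\begin{proof}
\emph{Step 1: reduction to a sum over primes.} For a function $f$ on $\Xi_1\times\dots\times\Xi_k$ let $\|f\|$ be its box norm. Thus $\|f\|^{2^k}$ is the mean, over all cubes, of the product of the values of $f$ at the vertices, conjugated according to parity. By repeated Cauchy--Schwarz,
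\begin{equation}\label{eq:box}|\mathbb E(ff_1\cdots f_k)|\leq\|f\|\end{equation}
whenever $|f_i|\leq1$ and $f_i$ does not depend on the $i$th variable.

Fix $\xi_{k+1},\dots,\xi_J$. At the cost of a factor $e^{O(R)}$ we may intersect $\Omega$ with one color class from Lemma \ref{lem:color}. It remains $k$-closed, since the color does not depend on $\xi_k$. Let $f=e(\langle x_\chi,y\rangle)$ on $\Omega$ and $f=0$ elsewhere. By \eqref{eq:box} it suffices to bound $\|f\|$.

In the mean defining $\|f\|^{2^k}$, fix the vertex $(\xi_i^{(0)})$, which we may assume lies in $\Omega$. For $(\xi_1,\dots,\xi_k)$ in the cell, put $a_i=\alpha_{\xi_i}-\alpha_{\xi_i^{(0)}}$ and define $f^*(\xi_1,\dots,\xi_k)=e(\Phi_\ba(\xi_k))$ if $\ba$ is liftable. Put $f^*=0$ in all other cases. By Proposition \ref{prop:recip} and because $\Omega$ is $k$-closed, the product over the cube with opposite vertex $(\xi_i)$ equals
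$$f^*(\xi_1,\dots,\xi_k)\,\overline{f^*(\xi_1,\dots,\xi_{k-1},\xi_k^{(0)})}\prod_{\omega\neq(1,\dots,1)}\mathbf 1_\Omega(\chi^\omega).$$
Every factor except the first omits a variable. By \eqref{eq:box}, $\|f\|^{2^k}$ is at most the mean of $\|f^*\|$ over $(\xi_i^{(0)})$.

Now expand $\|f^*\|^{2^k}$. For $i<k$ this introduces $\xi_i^{(1)},\xi_i^{(2)}$, and hence a tuple $\ba^\omega$ for each $\omega\in\{1,2\}^{k-1}$. We may assume that all these tuples are liftable, and we must bound the sum of $e(\sum_\omega\pm\Phi_{\ba^\omega}(\xi))$ over the $\xi\in\Xi_k$ with prescribed restrictions at $S$. By global reciprocity, prescribing these restrictions amounts to prescribing $\inv_\ell(\alpha_\xi\cup(m))$, where $\ell=\cond\xi$ and $(m)$ runs over the Kummer cocycles of the $S$-units. We detect this condition by orthogonality and fix $m$. Put
$$W=\bigoplus_\omega Q_{\ba^\omega},\qquad\bx=(\pm\bx^\omega)_\omega,\qquad\by=(\by^\omega)_\omega,\qquad\gamma=(m)+\sum_\omega\pm\gamma^\omega,$$
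so that $d\gamma=\bx\cup\by$. For $\varphi\in G$ which fixes $F_0$ and has $\psi(\varphi)\neq1$, put
$$\kappa(\varphi)=\gamma(\varphi)-\big((\varphi-1)^{-1}\bx(\varphi),\by(\varphi)\big),\qquad H(\varphi)=p\cdot\mathbf 1_{\kappa(\varphi)=0}-1.$$
Put $H(\varphi)=0$ for other $\varphi$. The unramified cocycle $(m)+\sum\pm\kappa_\ell^\omega$ takes the value $\kappa(\Frob_\ell)$ at Frobenius. Summing over the $p-1$ characters of each conductor, we are left with
\begin{equation}\label{eq:primesum}\sum_{\ell\in I_k}H(\Frob_\ell).\end{equation}

The formula
$$g(t,w,n)=\big(gt+(\bx(g),gw)-n\gamma(g),\ gw+n\by(g),\ n\big)$$
defines an action of $G$ on $\mu_p\oplus W^\vee\oplus\F_p$. For $\varphi$ as above, $\kappa(\varphi)=0$ exactly when $\varphi$ fixes a vector with $n=1$. So $H$ is a class function on $\Gal(F/\Q)$, where $F$ is the compositum of $F_0K_\psi$ and the field cut out by this action. The degree of $F$ is $O_J(1)$.

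\emph{Step 2: the constituents of $H$.} Assume that for each $i<k$ the conductors of $\xi_i^{(0)},\xi_i^{(1)},\xi_i^{(2)}$ are distinct. We claim that every irreducible character $\pi$ occurring in $H$ is ramified at every prime $r\notin\Sigma$ at which $\psi$ is ramified. In particular, $\pi\neq1$ and $n_d(\chi_0)\mid q(\pi)$.

Choose $u,w\in G^\circ$ such that
$$t_0:=(-1)^{k-1}(\bar x(w),y(u))-(\bar x(u),y(w))\neq0.$$
Let $\tau$ be an inertia element at $r$ with $\psi(\tau)\neq1$. Then $\tau-1$ acts bijectively on the finite module $(\bar x,y)(G^\circ)$. So without changing $t_0$ we may take $u=[\tau,u_0]$ and $w=[\tau,w_0]$ with $u_0,w_0\in G^\circ$. In particular, $u$ and $w$ act trivially on $W$. Let $\tau_i$ be an inertia element at the conductor of $\xi_i^{(1)}$ with $\xi_i^{(1)}(\tau_i)=\zeta$, and put
$$u'=[\tau_1,[\tau_2,\dots,[\tau_{k-1},u]\dots]],\qquad g=[u',w].$$

If some $\omega_i=2$, then $\tau_i$, and hence $g$, is trivial in the group through which $\bx^\omega,\by^\omega,\gamma^\omega$ factor. Now let $\omega=(1,\dots,1)$. Then $\tau_i-1$ acts as $\epsilon_i$ on $Q_{\ba^\omega}$ and as $-\epsilon_i$ on its dual, so
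$$\bx^\omega(u')=\epsilon\,\bar x(u),\qquad\by^\omega(u')=(-1)^{k-1}\epsilon\,y(u).$$
The equation $d\gamma^\omega=\bx^\omega\cup\by^\omega$ gives
$$\gamma^\omega(g)=(\bx^\omega(w),\by^\omega(u'))-(\bx^\omega(u'),\by^\omega(w))=t_0.$$
The cocycles $\bx$, $\by$ and $(m)$ vanish on the commutator $g$. Thus $g$ fixes $F_0K_\psi$ and $\kappa(\varphi g)=\kappa(\varphi)\pm t_0$. Therefore $H$ sums to zero on each coset of $\langle g\rangle$ in $\Gal(F/\Q)$, and $g\notin\ker\pi$. If $\pi$ were unramified at $r$, its kernel would contain $\tau$, hence $u$, hence $g$. This proves the claim.

\emph{Step 3: conclusion.} Apply Lemma \ref{lem:cheb} with $n_0$ large, $\vartheta=\eta/(16J)$, and $4^J(D+1)$ in place of $D$. Every $\pi$ above has $q(\pi)\leq X^{4J}$. At most $X^{\eta/3}$ primes divide an element of $\EE\cap[1,X^{4J}]$. Discard the tuples $(\xi_i^{(0)},\xi_i^{(1)},\xi_i^{(2)})_{i<k}$ which involve such a prime or a repeated conductor. By \eqref{eq:orderly} they form a proportion $\ll X^{-\eta/2}$.

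For the remaining tuples, $q(\pi)\in\EE$ forces $q(\pi)$ to be a product of primes in $S$. As $\chi_0$ avoids $\EE$, this gives $q(\pi)\leq\log X$. So Lemma \ref{lem:cheb}(2) applies, and \eqref{eq:primesum} is $\ll\#\Xi_k\exp(-c'\sqrt{\log X})$ for some $c'>0$. If $n_d(\chi_0)\geq X^\beta$, then $q(\pi)\geq X^\beta$ and Lemma \ref{lem:cheb}(1) gives the bound
$$\ll\#\Xi_k\big(X^{-\eta\nu}+X^{-4^J(D+1)\beta}\big)(\log X)^3.$$
Step 1 involved two extractions of a $2^k$th root. The proposition follows on taking $c$ and $\beta_0$ small.
\end{proof}

\subsection{Selmer Groups on a Grid}
For the rest of this section $\Gamma$ and $\Delta$ are as in Proposition \ref{prop:key}, and $J>m_0$. For a lattice $T$ put $w_j(\chi)=\#\Sel(T/\varpi^jT,\chi)$.

\begin{proposition}[Relative first moment]\label{prop:moment}
For $m_0\leq j\leq J$ we have
$$\frac1{\#\Gamma}\sum_{\chi\in\Gamma}\frac{w_j(\chi)}{w_{m_0}(\chi)}\ll jh^{j/2}+\Delta e^{O(R)},$$
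where the constant implied by $\ll$ does not depend on $j$ or $J$.
\end{proposition}
\begin{proof}
Fix a cell $\CC$. Each class in $\Sel(T/\varpi^jT,\chi)$ comes from a generating Selmer class of some submodule $N=T'/\varpi^jT$, namely of a minimal submodule from which it comes. By \eqref{eq:lattice} there are $O(j)$ submodules. Fix $N$, and let $g_k$ be the number of pairs $(\chi,x)$ with $\chi\in\CC$ and $x\in\Sel(N/\varpi^kN,\chi)$ generating.

For $1\leq k<j$ take $\widetilde M=N/\varpi^{k+1}N$ in Section \ref{sec:recip}, so that $M=N/\varpi^kN$ and $Q=\varpi^kN/\varpi^{k+1}N$. A class for $\widetilde M$ is generating exactly when its image for $M$ is, and then $\bar x$ is generating too. By \eqref{eq:lifts},
$$g_{k+1}=\TT(Q)\sum_{(\chi,x)}\ \sum_{y\in\Sel^\vee(Q)}e(\langle x,y\rangle).$$
By Lemma \ref{lem:deg}(1), the $k$-degenerate pairs $(\bar x,y)$ contribute at most $\TT(Q)h_k(T')g_k$. For the others, note that each class is represented by exactly $\#M$ cocycles. Group the cocycles according to their restriction $z\in M^B$, which determines $\bar x$ and whether $x$ is generating. Then apply Proposition \ref{prop:key} with $\Omega=\Omega(z)$. There are $e^{O(R)}$ pairs $(z,y)$, so
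$$g_{k+1}\leq\TT(Q)h_k(T')g_k+\Delta e^{O(R)}\#\Gamma.$$
Iterating, and using Lemma \ref{lem:deg}(1) again,
\begin{equation}\label{eq:gj}
g_j\ll h^{j/2}\,\TT(\varpi N)\,\#\Sel(N/\varpi N)\,\#\CC+\Delta e^{O(R)}\#\Gamma.
\end{equation}

Let $i\leq j$ be maximal with $T'\subset\varpi^iT$, and put $i'=\min(j,i+m_0)$. By \eqref{eq:lattice} the module $N'=\varpi^{i'}T/\varpi^jT$ lies in $\varpi N$, and $\TT(N')=1$ by \eqref{eq:tam}. So for \emph{every} $\chi\in\CC$, the inequality \eqref{eq:lower} gives
$$\TT(\varpi N)\,\#\Sel(N/\varpi N)\leq\#\Sel(N/N',\chi)\leq\#\Sel(\varpi^iT/\varpi^{i'}T,\chi)\leq w_{m_0}(\chi).$$
Now sum \eqref{eq:gj} over $N$, divide by $\min_{\CC}w_{m_0}\geq1$, and sum over the cells.
\end{proof}

\begin{theorem}\label{thm:grid}
Let $\delta(\Gamma)$ be the proportion of $\chi\in\Gamma$ with $H^1_f(\Q,V(\chi))\neq0$. Then
\begin{align}
\delta(\Gamma)&\ll J\Big(\frac{h^{1/2}}{\#(\Oo/\varpi)}\Big)^J+\Delta e^{O(R)},\label{eq:grid1}\\
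\delta(\Gamma)&\ll J^{-1}+\Delta e^{O(R^2)},\label{eq:grid2}
\end{align}
where the constants implied by $\ll$ do not depend on $J$.
\end{theorem}
\begin{proof}
For a lattice $T$, let $\mathcal S_k$ be the image of $\Sel(T/\varpi^kT,\chi)$ in $\Sel(T/\varpi T)$. Let $\mathcal S_k^\vee$ be the image of $\Sel^\vee(T/\varpi^kT,\chi)$ in $\Sel^\vee(\varpi^{k-1}T/\varpi^kT)=\Sel^\vee(T/\varpi T)$. Both are decreasing sequences of $\Oo$-modules. By \eqref{eq:tam},
$$\#\mathcal S_k=\#\mathcal S_k^\vee=w_k/w_{k-1}.$$
The group $H^1(G,T(\chi))$ is torsion-free by \eqref{eq:sah}. So if $H^1_f(\Q,V(\chi))\neq0$, the reduction of a primitive Selmer class spans a copy of $\Oo/\varpi$ in every $\mathcal S_k$. In this case $w_J/w_{m_0}\geq\#(\Oo/\varpi)^{J-m_0}$, and \eqref{eq:grid1} follows from Proposition \ref{prop:moment}.

We turn to \eqref{eq:grid2}. For $T\in\mathfrak L$ and $m_0<k\leq J$, put $M=T/\varpi^kT$. Let $\Gamma(T,k)$ be the set of $\chi\in\Gamma$ for which there are a generating $x\in\Sel(M,\chi)$ and a class $y\in\mathcal S_k^\vee$ such that $(\bar x,y)$ is not $k$-degenerate. We claim that
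\begin{equation}\label{eq:drop}
\#\Gamma(T,k)\leq2\,\#\{\chi\in\Gamma:\mathcal S_{k+1}^\vee\neq\mathcal S_k^\vee\}+\Delta e^{O(R^2)}\#\Gamma.
\end{equation}

Fix a cell. Let $U(\chi)\subset(M\oplus M^\vee)^B$ be the group of restrictions to $B$ of pairs of cocycles with classes in $\Sel(M,\chi)$ and $\Sel^\vee(M,\chi)$. By Lemma \ref{lem:B} this group determines $\mathcal S_k$ and $\mathcal S_k^\vee$, and hence whether $\chi\in\Gamma(T,k)$. For each value $U$ taken on $\Gamma(T,k)$, choose $z\in M^B$ and $y$ which witness this membership. By Lemma \ref{lem:closed}, for every subgroup $U'\supset U$ the set $\{\chi:U(\chi)\supset U'\}$ is a $k$-closed subset of $\Omega(z)$.

The group $(M\oplus M^\vee)^B$ has $e^{O(R^2)}$ subgroups, and the M\"obius function of its subgroup lattice is at most $e^{O(R^2)}$ in absolute value. Apply M\"obius inversion and Proposition \ref{prop:key} to the non-zero multiples of $y$. We find that $\langle x_\chi,y\rangle$ is equidistributed in $\frac1p\Z/\Z$ on the set $\{\chi:U(\chi)=U\}$, up to an error $\Delta e^{O(R^2)}\#\Gamma$. The right kernel of the pairing is $\mathcal S_{k+1}^\vee$, so $\langle x_\chi,y\rangle\neq0$ implies $\mathcal S_{k+1}^\vee\neq\mathcal S_k^\vee$. Summing over $U$ and over the cells proves \eqref{eq:drop}.

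For each $\chi$, the number of $k>m_0$ with $\mathcal S_{k+1}^\vee\neq\mathcal S_k^\vee$ is at most $\#\mathcal S_{m_0+1}^\vee=w_{m_0+1}/w_{m_0}$. So \eqref{eq:drop} and Proposition \ref{prop:moment} with $j=m_0+1$ give
\begin{equation}\label{eq:total}
\sum_{T\in\mathfrak L}\ \sum_{m_0<k\leq J}\#\Gamma(T,k)\ll\big(1+\Delta e^{O(R^2)}\big)\#\Gamma.
\end{equation}

Finally, let $0\neq x\in H^1_f(\Q,V(\chi))$. By \eqref{eq:lattice} there is a minimal lattice $T$ such that $x$ comes from $H^1(G,T(\chi))$. After scaling $x$ we may assume $T\in\mathfrak L$. By minimality, all reductions of $x$ are generating. The finite groups $\mathcal S_k^\vee$ are non-zero and decreasing, so they have a common element $y\neq0$. By Lemma \ref{lem:deg}(2), $\chi$ lies in $\Gamma(T,k)$ for at least one of any two consecutive $k$. Thus $\chi$ is counted at least $(J-m_0-1)/2$ times in \eqref{eq:total}, which gives \eqref{eq:grid2}.
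\end{proof}

\section{Applications to Abelian Varieties}\label{sec:appl}
In this section we cover the natural families of characters by grids and deduce the results stated in the introduction.

\subsection{Covering by Grids}
Write $\chi=\chi^\flat\xi$, where $\xi$ is the product of the components of order exactly $p$ outside $\Sigma$. Thus $\cond\xi=n_p(\chi)$, and $\psi$ depends only on $\chi^\flat$. For $m\mid d$, $m>1$, the characters unramified at the primes of $\Sigma$ whose non-trivial components all have order $m$ have the generating series
$$\prod_{\ell\equiv1\ (m),\ \ell\notin\Sigma}(1+\varphi(m)\ell^{-t}).$$
Comparison with the zeta function of $\Q(\mu_m)$ shows that
\begin{equation}\label{eq:linear}
\text{the number of such characters of conductor at most $Y$ is }\sim c_mY,\quad c_m>0.
\end{equation}

\begin{proposition}\label{prop:cover}
Let $0<\delta,\theta<1$ and $C\geq1$. There are $\beta_0>0$ and a set $\EE$ with $\#(\EE\cap[1,Z])\ll Z^{1/4}$ such that the following holds for fixed $0<\beta\leq\beta_0$ and large $X$. Fix $\chi^\flat$ and $Y$ with $X^\theta\leq Y\leq X/\cond\chi^\flat$. Consider the separated characters $\chi=\chi^\flat\xi$ with $\cond\xi\leq Y$ which avoid $\EE$ and satisfy one of the following:
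\begin{enumerate}
\item[(a)] $R(\chi)\leq(\log X)^{1/5}$;
\item[(b)] $h\leq\#(\Oo/\varpi)$, $n_d(\chi)\geq X^\beta$ and $R(\chi)\leq C\beta\log X$.
\end{enumerate}
Then at most $\delta Y$ of them have $H^1_f(\Q,V(\chi))\neq0$.
\end{proposition}
\begin{proof}
It suffices to prove the bound $O(\delta Y)$. Choose $J$ so large that the first term of \eqref{eq:grid2} is at most $\delta$, and likewise for \eqref{eq:grid1} when $h\leq\#(\Oo/\varpi)$. Below we choose $\eta$ in terms of $J,\delta,\theta$. We then take $D$ large in terms of $J$ and $C$, and take $\beta_0$ and $\EE$ from Proposition \ref{prop:key}.

Consider the intervals $((1+1/J)^i,(1+1/J)^{i+1}]$, $i\in\Z$, contained in $[X^\eta,X^\theta]$. We may assume that some $\chi$ satisfies the hypotheses, so that \eqref{eq:orderly} holds for these intervals. Let $t(\xi)$ be the number of orderly primes in them which divide $\cond\xi$. By \eqref{eq:orderly} and the standard upper bound for sums of non-negative multiplicative functions \cite[Theorem III.3.5]{Te},
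$$\sum_{\cond\xi\leq Y}2^{-t(\xi)}\ll Y(\eta/\theta)^{c_1},$$
where $c_1>0$ depends only on $V$ and $d$. For small $\eta$, it follows that $t(\xi)>J$ with at most $\delta Y$ exceptions.

Each interval has $\sum1/\ell\ll_\eta1/\log X$, there are $O_J(\log X)$ intervals, and at most $1/\eta$ of them contain a divisor of $\cond\chi^\flat$. So by \eqref{eq:linear}, with $o(Y)$ further exceptions, no prime factor of $\cond\xi$ shares one of these intervals with another prime factor of $\cond\chi$.

For each remaining $\chi$, remove the components at the $J$ smallest primes counted by $t(\xi)$. The resulting character $\chi_0$ is still separated because $t(\xi)>J$. It avoids $\EE$ and satisfies (a) or (b). Together with the intervals containing the removed primes, it defines a grid containing $\chi$. The same rule returns the same $\chi_0$ and the same intervals for every member of that grid, so distinct grids obtained in this way are disjoint. Their members have the form $\chi^\flat\xi'$ with $\cond\xi'\leq(1+1/J)^JY\leq3Y$, so their total size is $O(Y)$.

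In case (a) we have $\Delta e^{O(R^2)}=o(1)$ with $\Delta=\exp(-c\sqrt{\log X})$. In case (b) we have $\Delta e^{O(R)}=o(1)$ with $\Delta=X^{-D\beta}$. The result now follows from Theorem \ref{thm:grid}.
\end{proof}

We record some consequences of \eqref{eq:count} and \eqref{eq:linear}. They follow by writing $\chi$ as a product of its components in $\Sigma$, for which there are boundedly many choices, and of one character as in \eqref{eq:linear} for each $m\mid d$, $m>1$. First,
\begin{equation}\label{eq:flat}
\sum_{\cond\chi^\flat\leq X}\frac X{\cond\chi^\flat}\ll\#\KK_d(X).
\end{equation}
Second, for each $m$ and fixed $\theta>0$, the proportion of $\chi\in\KK_d(X)$ with $n_m(\chi)\leq X^\theta$ is $O(\theta)$. Third, for squarefree $q$ the proportion with $q\mid\cond\chi$ is $\ll\sigma_0(q)^{O(1)}/q$. Hence $100\%$ of $\chi\in\KK_d(X)$ are separated, avoid $\EE$, and are ramified at no more than $(\log X)^{1/6}$ primes. We call such characters \emph{typical}.

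\subsection{Proofs of Main Results}
Let $A/\Q$ be an abelian variety of conductor $N$, and let $\Sigma$ consist of $\infty$ and the primes dividing $dN$. By Faltings \cite{Fa}, $V_pA\otimes L$ is semisimple, and each irreducible summand $V$ is cut out of $V_pA'\otimes L$ by an idempotent of $\mathrm{End}(A')\otimes L$, for a simple factor $A'$ of $A$. The spaces $\mathrm{Lie}(A')$ and $H_1(A'(\C),\Q)^\pm$ are modules of the same $\Q$-dimension over the division algebra $\mathrm{End}(A')\otimes\Q$. They are therefore isomorphic, and $V$ is balanced.

By the Kummer map, $\rk(A,\chi)=0$ if $H^1_f(\Q,V(\chi))=0$ for each of the finitely many summands $V$. If $p$ is $(A,d)$-regular, then each summand has $h\leq\#(\Oo/\varpi)$ by Lemma \ref{lem:deg}(3). Since $F_0\subset\Q(A[p])$, class field theory gives
\begin{equation}\label{eq:R}
R(\chi)\leq r_p(\chi)+(\log X)^{1/6}+O(1)\quad\text{for typical }\chi.
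\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\delta>0$, and apply Proposition \ref{prop:cover} to each summand $V$ with $\theta=\delta$, $C=1$ and $\beta=\min(\beta_0,\delta)$. Apart from a proportion $O(\delta)$, the characters in $\KK_d(X)$ are typical and satisfy $n_p(\chi)\geq X^\theta$ and $n_d(\chi)\geq X^\beta$. For them $Y=X/\cond\chi^\flat$ is at least $X^\theta$. By \eqref{eq:R}, almost all of them satisfy (a) in case (2). In case (3) we have $r_p(\chi)=o(\log X)$, so they satisfy (b). Summing over $\chi^\flat$ with \eqref{eq:flat}, we find that $H^1_f(\Q,V(\chi))\neq0$ for a proportion $O(\delta)$ of $\KK_d(X)$. As $\delta$ is arbitrary, this proves cases (2) and (3).

In case (1) take $p=3$. Then $F_0$ is multiquadratic and $\psi$ is quadratic. The $3$-rank of $\Cl_{F_0K_\psi}$ is the sum of the $3$-ranks for its quadratic subfields. These subfields correspond to characters $\lambda$ and $\lambda\psi$, with $\lambda$ in a fixed finite set. By Davenport--Heilbronn \cite{DH}, $\#\Cl_K[3]$ has bounded mean over quadratic fields $K$. Hence the number of $\psi$ of conductor at most $Z$ for which the $3$-rank of $\Cl_{F_0K_\psi}$ exceeds $(\log X)^{1/6}$ is
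$$\ll Z\exp(-c_2(\log X)^{1/6})$$
for some $c_2>0$. By \eqref{eq:linear}, a given $\psi$ of conductor $n$ occurs for $\ll\sigma_0(n)^2X/n$ characters in $\KK_6(X)$. By dyadic summation and Cauchy--Schwarz, these $\psi$ account for
$$\ll X(\log X)^{O(1)}\exp(-\tfrac12c_2(\log X)^{1/6})=o(X)$$
characters. So (a) holds for $100\%$ of $\KK_6(X)$, and we conclude as before.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uncond}]
For (1), let $p$ be the smallest prime factor of $d$. By the conductor--discriminant formula,
$$|\disc K_\chi|^{1/(d-d/p)}=n_p(\chi)\,D(\chi^\flat),\qquad D(\chi^\flat):=\prod_{m\mid d,\ m>p}n_m(\chi)^{\frac{1-1/m}{1-1/p}}.$$
We count the characters for which this quantity is at most $Z$. There are $\gg Z$ of them. All exponents in $D(\chi^\flat)$ exceed $1$, so $\sum1/D(\chi^\flat)$ converges by \eqref{eq:linear}. Thus, given $\delta>0$, all but $\delta Z$ of the characters have $\chi^\flat$ in a finite set independent of $Z$.

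For each $\chi^\flat$ in this set put $Y=Z/D(\chi^\flat)$, $X=Y\cond\chi^\flat$ and $\theta=1/2$. The characters under consideration are separated, since their conductors are prime to $dN$. By \eqref{eq:linear}, all but $o(Y)$ of them are typical. As $\psi$ is fixed, these satisfy (a). Proposition \ref{prop:cover} and the convergence of $\sum1/D(\chi^\flat)$ now show that only $O(\delta Z)$ characters have $\rk(A,\chi)\neq0$.

For (2), let $p$ be $(A,d)$-regular and let $\beta>0$ be small. Consider tuples consisting of one character as in \eqref{eq:linear} for each $m\mid d$, $m>1$, whose conductors $n_m$ satisfy
$$X^\beta\leq n_m\leq X^{2\beta}\quad(m\neq p),\qquad\prod_mn_m\leq X.$$
Their number is $\sim(\prod_mc_m)X(\beta\log X)^{\sigma_0(d)-2}$. Asymptotically, the proportion of tuples in which two conductors share a prime is $O_d(\sum_{\ell\notin\Sigma}\ell^{-2})$. After enlarging $\Sigma$, independently of $\beta$, this is less than $1/2$. Multiplying out the coprime tuples gives a set $\mathcal F\subset\KK_d(X)$ with
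$$\#\mathcal F\gg X(\beta\log X)^{\sigma_0(d)-2}\gg\sum_{\chi^\flat}\frac X{\cond\chi^\flat}.$$
Here the sum runs over the $\chi^\flat$ occurring in $\mathcal F$, and the constants do not depend on $\beta$.

The trivial bound for class numbers gives $r_p(\chi)\ll\log\cond\psi\ll\beta\log X$ on $\mathcal F$. By \eqref{eq:R}, the typical members of $\mathcal F$ satisfy (b) with a constant $C$ independent of $\beta$. Apply Proposition \ref{prop:cover} with this $C$, with $\theta=1/2$, and with a small $\delta$. Then fix $\beta\leq\beta_0$ so small that $\cond\chi^\flat\leq X^{1/2}$ on $\mathcal F$. We find that $\rk(A,\chi)=0$ for all but a proportion $O(\delta)$ of $\mathcal F$. By \eqref{eq:count} this is a positive proportion of $\KK_d(X)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:CM}]
For the characters counted above we have shown that $H^1_f(\Q,V_pE\otimes\chi)=0$. Burungale and Tian \cite{BT1} prove the following for every CM newform $f$ of even weight $k$, of any level and nebentypus, and for every prime $p$: if the Bloch--Kato Selmer group of the $p$-adic representation $V_f(k/2)$ vanishes, then $L(f,k/2)\neq0$. We apply this to the twist of the newform of $E$ whose representation is $V_pE\otimes\chi$. The vanishing of $L(E,\chi,1)$ depends only on the Galois orbit of $\chi$ \cite{Sh}, so $L(E,\chi,1)\neq0$. The last claim follows because the curves $y^2=x^3+k$ have complex multiplication and a rational $3$-isogeny.
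\end{proof}

\end{document}
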